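\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\h}{\mathcal H}
\newcommand{\E}{\mathfrak E}
\newcommand{\uu}{\mathfrak u}
\newcommand{\vv}{\mathfrak v}
\newcommand{\zz}{\mathfrak z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\rr}{\mathbb R}
\newcommand{\e}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\es}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mt}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
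\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Large deviations for stationary measures of the nonlinear wave equation driven by a single Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the damped wave equation
$$
\p_t^2u+\gamma\p_tu-\Delta u+f(u)=h(x)+\sqrt\es\,\vartheta(t,x)
$$
in a bounded domain $D\subset\rr^3$, where $f$ has at most cubic growth and $\vartheta$ is white in time. Martirosyan proved a large deviations principle for its stationary measures when $f$ is subcubic, $h$ is generic, and the noise excites every eigenfunction of the Laplacian. We show that one eigenfunction is enough. For a class of nonlinearities containing the $\phi^4$ and sine-Gordon models, and for $h$ in an open dense set, the stationary measure is unique and exponentially mixing for small $\es$, and it obeys the large deviations principle with the Freidlin--Wentzell rate function. There is no restriction on the damping, on the number of equilibria, or on their instability indices. We also treat noise supported in an arbitrarily small open set. The proof rests on a shadowing property which requires the equation to be stabilizable only at its equilibria.
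\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
This paper concerns the small-noise behavior of stationary measures of the equation
\begin{equation}\label{eq}
\p_t^2u+\gamma\p_tu-\Delta u+f(u)=h(x)+\sqrt\es\,\vartheta(t,x),\qquad u|_{\p D}=0.
\end{equation}
Here $D\subset\rr^3$ is a bounded connected smooth domain, $\gamma>0$, and the phase space is $\h=H^1_0(D)\times L^2(D)$. The basic example of a random force is
\begin{equation}\label{noise0}
\vartheta(t,x)=\sum_{j\ge1}b_j\dot\beta_j(t)e_j(x),\qquad\sum_{j\ge1}\lambda_jb_j^2<\infty,
\end{equation}
where the $\beta_j$ are independent standard Brownian motions and the $e_j$ are the normalized Dirichlet eigenfunctions of $-\Delta$, with eigenvalues $\lambda_1<\lambda_2\le\dots$.

For $\es=0$ the equation may have many stable equilibria. One would like to know which of them survive a small random perturbation, and how unlikely the other states become. Martirosyan \cite{Mar17} answered this question by proving a large deviations principle (LDP) for generic $h$, under the hypothesis that \emph{all} the $b_j$ are positive. We prove that it suffices for \emph{one} of them to be non-zero. The following statement is a particular case of the results of Section~\ref{s:result}.

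\begin{mt}
Let $f(u)=u^3-\lambda u$ with $\lambda\in\rr$, or $f(u)=\lambda\sin u$ with $\lambda\ne0$. Let $\gamma>0$, and assume that at least one coefficient in \eqref{noise0} is non-zero. Then the following holds for every $h$ in an open dense subset of $H^1_0(D)$. For all sufficiently small $\es>0$, equation \eqref{eq} has a unique stationary measure $\mu^\es$, and the law of any solution converges to it exponentially fast. There is a function $\cV:\h\to[0,\infty]$ with compact level sets such that
$$
-\inf_{\operatorname{int}\Gamma}\cV\le\liminf_{\es\to0}\es\ln\mu^\es(\Gamma)\le\limsup_{\es\to0}\es\ln\mu^\es(\Gamma)\le-\inf_{\overline\Gamma}\cV
$$
for all Borel sets $\Gamma\subset\h$. The function $\cV$ is given by formula \eqref{rate} below, and it vanishes only at Lyapunov stable equilibria.
\end{mt}

Thus the Freidlin--Wentzell description is valid for $\vartheta=\dot\beta(t)e_1(x)$, whatever the dimension of the attractor. The genericity of $h$ cannot be dropped; see the end of Section~\ref{s:result}.

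\medskip
Let us place this result among earlier works. The finite-dimensional theory for elliptic diffusions is due to Freidlin and Wentzell \cite{FW}. Rey-Bellet and Thomas \cite{RT} extended it to a chain of oscillators with degenerate noise. For PDEs whose limiting dynamics is trivial, the LDP for stationary measures goes back to Sowers \cite{Sow} and Cerrai and R\"ockner \cite{CR}; see \cite{BC,LTZ} for later results, and \cite{CSX} for deviations from a stable steady state of kicked dispersive equations. Non-trivial dynamics was first treated in \cite{Mar17}, which is the work closest to ours. For the Navier--Stokes system with a general force, an upper bound is proved in \cite{Mar18}. Liu, Lu, Shi and Wang \cite{LLSW} recently obtained an upper bound for the Navier--Stokes and sine-Gordon equations with a finite-dimensional noise. Their noise has to cover all determining modes, and their lower bound requires the attractor to be a point. We know of no earlier full LDP for stationary measures of a white-forced PDE with several stable states in which the noise does not cover the determining modes.

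The mixing theory for highly degenerate noise is much more developed. It begins with Hairer and Mattingly \cite{HM06,HM08}. Methods based on controllability can be found in \cite{Shi,KNS,LXZ}. For the wave equation, mixing with non-degenerate noise is proved in \cite{Mar14}, and a spectral gap for the cubic equation with degenerate noise was recently obtained by Liu and Lu \cite{LL}. These papers deal with a noise of fixed amplitude. Our mixing statement is limited to small $\es$, but it needs neither Malliavin calculus nor a bracket condition.

\medskip
We now describe the ideas of the proof. In \cite{Mar17}, non-degeneracy enters through a Foia\c s--Prodi estimate. Two trajectories are brought together by cancelling the difference of the nonlinear terms on the first $N$ modes, where $N$ grows with the energy. This gives both the mixing and the semicontinuity of the quasipotential which makes the upper and lower bounds match. With a scalar control no such cancellation is possible.

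Our observation is that \emph{control is needed only near the equilibria}. Since the energy decreases along the unperturbed flow, a controlled trajectory of bounded action spends a bounded total time away from them. During that time a perturbation grows by a bounded factor. During the rest of the time it can be damped by a linear feedback, provided that the linearized equation at each equilibrium is stabilizable. This is a condition on finitely many eigenfunctions of a Schr\"odinger operator, and we show that it holds for generic $h$ even if the noise is one-dimensional. We obtain a shadowing property, uniform in time, which replaces the Foia\c s--Prodi estimate. When $\es$ is small, the same feedback works in the mean along random trajectories and gives mixing.

The rate function is then identified without a Markov chain on the boundary. Following an idea of Puhalskii \cite{Puh03,Puh23}, we pass to a subsequence along which some LDP holds and use the balance of probability fluxes in the stationary regime. Finally, to get uniqueness we need to bring all initial states close to one point. We do this by a rapidly oscillating scalar control, in the spirit of \cite{AS}, which makes the averaged energy convex.

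\medskip
Section~\ref{s:1} contains the general statements and the scheme of the proof. The shadowing property is established in Section~\ref{s:2}. Stationary measures are studied in Section~\ref{s:3}, and their large deviations in Section~\ref{s:4}. In Section~\ref{s:5} we verify the hypotheses of the general theorem. A priori estimates are collected in the appendix.

\section{Main result and scheme of its proof}\label{s:1}
We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2(D)$, and we set $\|u\|_1=\|\nabla u\|$ and $|\uu|^2=\|u\|_1^2+\|v\|^2$ for $\uu=[u,v]\in\h$. The open ball of radius $r$ about $\uu$ is $B(\uu,r)$, and the closed ball of radius $R$ about the origin is $B_R$.

\subsection{Large deviations: standard facts}\label{s:facts}
A \emph{rate function} on a Polish space is a function with values in $[0,\infty]$ and compact level sets. The LDP means the inequalities of the Main Theorem; along a sequence $\es_n\to0$ it is defined in the same way. We use the uniqueness of the rate function, the contraction principle, and the fact that rate functions of independent sequences add up; see \cite[Chapter~4]{DZ}. We also need the following compactness criterion; see \cite[Chapter~3]{FK}.

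\medskip\noindent
{\it Let $(\mathfrak m_n)$ be probability measures on a complete separable metric space, and let $\es_n\to0$. Suppose that for any $M,\delta>0$ there is a compact set $\cK$ such that
\begin{equation}\label{tight}
\limsup_{n\to\infty}\es_n\ln\mathfrak m_n\{\dist(\cdot,\cK)\ge\delta\}\le-M.
\end{equation}
Then a subsequence of $(\mathfrak m_n)$ satisfies the LDP with some rate function.}

\subsection{Main result}\label{s:result}
Throughout the paper $h\in L^2(D)$, and $f\in C^2(\rr)$ and its primitive $F$ satisfy
\begin{gather}
|f''(u)|\le C(1+|u|),\label{growth}\\
F(u)\ge-\nu u^2-C,\qquad f(u)u-F(u)\ge-\nu u^2-C,\label{diss}
\end{gather}
where $0<\nu\le\lambda_1/8$. We allow any noise of the form
$$
\vartheta(t,x)=\sum_{j\ge1}\dot\beta_j(t)g_j(x),\qquad g_j\in H^1_0(D),\quad\sum_{j\ge1}\|g_j\|_1^2<\infty.
$$
Define $G:\ell^2\to H^1_0$ by $G\ph=\sum\ph_jg_j$. Its adjoint $G^*\psi=((\psi,g_j))_{j\ge1}$ is a compact operator from $L^2$ to $\ell^2$.

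For a continuous curve $\zeta:\rr_+\to H^1_0$ with $\zeta(0)=0$, let $S(t;\vv,\zeta)=[u(t),\dot u(t)]$ be the solution issued from $\vv\in\h$ of equation \eqref{eq} with $\p_t\zeta$ in place of $\sqrt\es\,\vartheta$. By Lemma~\ref{l:apriori}, it exists for all $t\ge0$, and on finite time intervals it is a Lipschitz function of $(\vv,\zeta)$ on bounded sets. A \emph{control} is a function $\ph\in L^2(\rr_+;\ell^2)$, and its \emph{action} is $J(\ph)=\frac12\int_0^\infty|\ph|_{\ell^2}^2\dd t$. We put
$$
\zeta^\ph(t)=\int_0^tG\ph\dd s,\qquad S^\ph(t;\vv)=S(t;\vv,\zeta^\ph),\qquad\zeta^\es(t)=\sqrt\es\sum_j\beta_j(t)g_j.
$$
The solutions $S(t;\vv,\zeta^\es)$ of \eqref{eq} form a Feller process, whose transition function and semigroup are denoted by $P_t$. As in \cite{Mar17}, the quasipotential is defined by
$$
V(\vv,\uu)=\lim_{\eta\to0}\ \inf\{J(\ph):\ |S^\ph(t;\vv)-\uu|<\eta\text{ for some }t\ge0\}.
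$$

A non-empty closed set is called \emph{invariant} if all the maps $S^\ph(t;\cdot)$ send it into itself, and \emph{minimal} if, in addition, it has no proper invariant subset. The smallest invariant set containing $\vv$ is the closure $\cR(\vv)$ of the set of all points $S^\ph(t;\vv)$. The curves $\zeta^\ph$ are dense in the support of the law of $\zeta^\es$, so a solution of \eqref{eq} issued from an invariant set almost surely stays in it.

Let $\E$ be the set of equilibria $\hat\uu=[\hat u,0]$ of the equation with $\es=0$, and let $\E(\delta)$ be its open $\delta$-neighborhood. The set $\E$ is compact, and the functions $\hat u$ form a compact subset of $H^2(D)\subset C(\overline D)$; see Section~\ref{s:generic}. We write $\cL_u=-\Delta+f'(u)$, with the Dirichlet condition, and make two hypotheses.

\begin{itemize}
\item[\bf(F)] The set $\E$ is a finite union of disjoint compact sets $\E_1,\dots,\E_\ell$, and any two points of $\E_i$ are joined by a rectifiable curve in $\E_i$.
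\item[\bf(S)] If $\hat\uu\in\E$ and $\psi$ is an eigenfunction of $\cL_{\hat u}$ with a non-positive eigenvalue, then $G^*\psi\ne0$.
\end{itemize}
Both are satisfied in the setting of \cite{Mar17}, where $\E$ is finite and $G^*$ is injective.

Choose points $\hat\uu_i\in\E_i$ and set $V_{ij}=V(\hat\uu_i,\hat\uu_j)$. For a minimal set $\cX$, let $\cC=\{i:\E_i\subset\cX\}$. For $i\in\cC$, let $W_i$ be the minimum of $\sum_{(m\to n)}V_{mn}$ over all trees with vertex set $\cC$ whose edges $m\to n$ are directed towards the root $i$. (All trees are admitted, as in \cite[Chapter~6]{FW}, and not only linear chains.) We define
\begin{equation}\label{rate}
\cV_\cX(\uu)=\min_{i\in\cC}\,[W_i+V(\hat\uu_i,\uu)]-\min_{i\in\cC}W_i.
\end{equation}
By Lemma~\ref{l:V}, the set $\cC$ is non-empty, the numbers $V_{ij}$ are finite for $i,j\in\cC$, and nothing depends on the choice of the points $\hat\uu_i$.

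\begin{theorem}\label{t:main}
Assume \eqref{growth}, \eqref{diss}, {\rm(F)} and {\rm(S)}. Then the number of minimal sets is finite and positive, they are pairwise disjoint, and there is $\es_0>0$ such that the following holds.
\begin{itemize}
\item[\rm(i)] For $0<\es\le\es_0$, each minimal set $\cX$ carries exactly one stationary measure $\mu^\es_\cX$, and every stationary measure is a convex combination of these. There are $C_\es,c_\es>0$ such that
\begin{equation}\label{mixing}
\Bigl|P_t\chi(\vv)-\int\chi\dd\mu^\es_\cX\Bigr|\le C_\es e^{-c_\es t}(1+|\vv|^4)\bigl(\sup|\chi|+\operatorname{Lip}\chi\bigr)
\end{equation}
for all $t\ge0$, $\vv\in\cX$ and bounded Lipschitz $\chi$. If $\cX$ is the only minimal set, this is true for all $\vv\in\h$.
\item[\rm(ii)] The family $(\mu^\es_\cX)$ satisfies the LDP in $\h$ with rate function $\cV_\cX$.
\item[\rm(iii)] The set $\{\cV_\cX=0\}$ is the union of those $\E_i$, $i\in\cC$, for which $W_i$ is minimal. Each of these $\E_i$ is Lyapunov stable in $\h$ for the unperturbed flow.
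\end{itemize}
\end{theorem}

The next result shows how little noise the hypotheses require.

\begin{proposition}\label{p:verify}
Assume \eqref{growth} and \eqref{diss}.
\begin{itemize}
\item[\rm(a)] Suppose that some $g_j$ is non-zero and that $f''$ does not vanish identically on any interval. Then, for $h$ in an open dense subset of $L^2(D)$, the set $\E$ is finite and {\rm(S)} holds. The same is true with $H^1_0(D)$ in place of $L^2(D)$.
\item[\rm(b)] If $f$ is real-analytic, then {\rm(F)} holds for every $h$. If the closed span of the $g_j$ in $L^2(D)$ contains $L^2(\omega)$ for a non-empty open set $\omega\subset D$, then {\rm(S)} holds for every $h$.
\item[\rm(c)] Suppose that some $g_j$ belongs to $H^2(D)$ and is non-zero almost everywhere, and that for some $\kappa\in[0,\lambda_1)$
\begin{equation}\label{onesided}
f(y)-f(y')\ge-\kappa(y-y')-C\min(1,y-y')\qquad\text{for }y\ge y'.
\end{equation}
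Then, for every $h$, there is at most one minimal set.
\end{itemize}
\end{proposition}

The Main Theorem follows from Theorem~\ref{t:main} and assertions (a) and (c). Indeed, both nonlinearities in it satisfy \eqref{growth}, \eqref{diss} and \eqref{onesided} with $\kappa=0$, and each $e_j$ is analytic in $D$, hence non-zero almost everywhere. By (b), Theorem~\ref{t:main} also applies to every $h$ when $f$ is analytic and the noise is non-degenerate on an arbitrarily small open set. We do not claim that the minimal set is unique in that case.

\medskip
{\it An example.} Let $f(u)=u^3-\lambda u$ with $\lambda_1<\lambda<\lambda_2$. Then $\cL_{\hat u}$ has at most one non-positive eigenvalue, and the corresponding eigenfunction is positive. So for $\vartheta=\dot\beta e_1$ and \emph{every} $h$, Theorem~\ref{t:main} applies, with a single minimal set.

Now let $h=0$, let $D$ be symmetric under $x_1\mapsto-x_1$, and let $\vartheta=\dot\beta e_j$ with $e_j$ odd in $x_1$. The odd functions form an invariant subspace. They are orthogonal to $e_1$, so the only equilibrium in this subspace is $0$, and it is linearly stable there. The proof of Theorem~\ref{t:main}, carried out in this subspace, gives stationary measures converging to the Dirac mass at $0$. But $0$ is unstable in $\h$. Hence one can drop neither (S) in Theorem~\ref{t:main} nor the genericity of $h$ in the Main Theorem.

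\subsection{Scheme of the proof}\label{s:scheme}
Until the end of Section~\ref{s:4}, the hypotheses of Theorem~\ref{t:main} are in force.

\medskip
{\it Shadowing.} The following property is the basis of the argument.

\begin{proposition}\label{p:shadow}
For any $R,M>0$ there are $C,c>0$ with the following property. If $\vv\in B_R$, $J(\ph)\le M$ and $|\vv'-\vv|\le1/C$, then there is a control $\ph'$ such that
$$
\|\ph'-\ph\|_{L^2(\rr_+;\ell^2)}\le C|\vv'-\vv|,\qquad|S^{\ph'}(t;\vv')-S^\ph(t;\vv)|\le Ce^{-ct}|\vv'-\vv|\quad\text{for }t\ge0.
$$
\end{proposition}

It implies that $V$ is lower semicontinuous in both variables jointly. The correction $\ph'-\ph$ does not anticipate the future. We can therefore apply it to random trajectories and remove it by the Girsanov theorem, which leads to assertion (i).

\medskip
{\it Balance of fluxes.} Fix a minimal set $\cX$ and write $\mu^\es=\mu^\es_\cX$.

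\begin{proposition}\label{p:balance}
Any sequence $\es_n\to0$ has a subsequence along which $(\mu^\es)$ satisfies the LDP with some rate function $I$. The numbers $I_i=I(\hat\uu_i)$, $i\in\cC$, are finite, and
\begin{equation}\label{repr}
I(\uu)=\min_{i\in\cC}\,[I_i+V(\hat\uu_i,\uu)],\qquad\min_{i\in\cC}I_i=0.
\end{equation}
For every partition of $\cC$ into two non-empty sets $\cA$ and $\cB$, we have
\begin{equation}\label{balance}
\min_{i\in\cA,\,j\in\cB}\,[I_i+V_{ij}]=\min_{i\in\cA,\,j\in\cB}\,[I_j+V_{ji}].
\end{equation}
\end{proposition}

{\it Derivation of the LDP.} Let us deduce assertion (ii) from this proposition. We first note that the numbers $W_i$ also satisfy \eqref{balance}. Consider the Markov chain on $\cC$ with jump rates $q_{ij}=e^{-V_{ij}/s}$, where $s>0$. By the tree formula \cite[Chapter~6, \S3]{FW}, it has the invariant measure $\pi_i=\sum\prod_{(m\to n)}q_{mn}$, where the sum is over the trees with root $i$. Invariance gives
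$$
\sum_{i\in\cA,\,j\in\cB}\pi_iq_{ij}=\sum_{i\in\cA,\,j\in\cB}\pi_jq_{ji}.
$$
Applying $-s\ln(\cdot)$ and letting $s\to0$, we obtain \eqref{balance} with $W$ in place of $I$.

Now let $m=\min_{i\in\cC}(I_i-W_i)$, and let $\cA$ be the set of indices at which this minimum is attained. Suppose that $\cB=\cC\setminus\cA$ is non-empty. When $W$ is replaced by $I$, the left-hand side of \eqref{balance} changes by exactly $m$, and the right-hand side by more than $m$. This is impossible, so $I_i=W_i+m$ for all $i\in\cC$. By \eqref{repr}, $I=\cV_\cX$. Since this function does not depend on the subsequence, the whole family satisfies the LDP.

\section{Shadowing of controlled trajectories}\label{s:2}
We use the energy
$$
\cE(\uu)=\tfrac12|\uu|^2+\int_DF(u)\dd x-(h,u),\qquad\uu=[u,v],
$$
as well as the Lyapunov function $\Phi\ge1+|\uu|^2/4$ and the constants $\alpha,\varkappa>0$ of Lemma~\ref{l:apriori}.

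\subsection{Time spent away from the equilibria}
\begin{lemma}\label{l:visits}
For any $\tau,R,M,\delta>0$ there is an integer $n_0\ge1$ such that, if $\vv\in B_R$ and $J(\ph)\le M$, then $S^\ph(k\tau;\vv)\notin\E(\delta)$ for at most $n_0$ integers $k\ge0$.
\end{lemma}
\begin{proof}
By \eqref{bounded}, these trajectories satisfy $\int_0^\infty(\|\dot u\|^2+|\ph|^2)\dd t\le C(R,M)$. If the lemma is false, then for each $n$ one of them, say $\uu_n$ with control $\ph_n$, has at least $2n$ exceptional indices. So there is $k_n\ge n$ such that
$$
\uu_n(k_n\tau)\notin\E(\delta),\qquad\int_{k_n\tau}^{(k_n+1)\tau}(\|\dot u_n\|^2+|\ph_n|^2)\dd t\le C/n.
$$
By Lemma~\ref{l:compact}, a subsequence of $\uu_n(k_n\tau)$ converges to a point $\zz\notin\E(\delta)$. By continuity of $S$, the unperturbed trajectory issued from $\zz$ has zero velocity on $[0,\tau]$. Hence $\zz\in\E$, a contradiction.
\end{proof}

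\subsection{Stabilization near an equilibrium}
For $\hat\uu\in\E$, consider the linearized equation
\begin{equation}\label{lin}
\p_t^2z+\gamma\p_tz+\cL_{\hat u}z=G\xi,\qquad\zz=[z,\dot z].
\end{equation}

\begin{lemma}\label{l:linear}
There are $\tau\ge2/\alpha$ and $C_0>0$ such that for every $\hat\uu\in\E$ there is a linear operator $K_{\hat\uu}:\h\to L^2(0,\tau;\ell^2)$ of norm at most $C_0$ for which the solutions of \eqref{lin} with $\xi=K_{\hat\uu}\zz(0)$ satisfy $|\zz(\tau)|\le\frac14|\zz(0)|$.
\end{lemma}
\begin{proof}
Fix $\hat\uu$, and let $\mathsf P$ be the spectral projection of $\cL_{\hat u}$ corresponding to $(-\infty,0]$. It has finite rank. We claim that the projection of \eqref{lin} to its range is controllable on $[0,1]$. If not, there is a non-zero solution of $\ddot p-\gamma\dot p+\cL_{\hat u}p=0$ in that range with $G^*p\equiv0$. Applying $\p_t^2-\gamma\p_t$ repeatedly, we get $G^*\cL_{\hat u}^kp\equiv0$ for all $k$. Hence $G^*$ annihilates each spectral component of $p(t)$, and (S) gives $p\equiv0$, which proves the claim.

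Thus there is a control supported in $[0,1]$ and depending linearly and continuously on $\zz(0)$ for which $\mathsf Pz(t)=0$ when $t\ge1$. On the kernel of $\mathsf P$ the operator $\cL_{\hat u}$ is positive definite, so the damping gives $|\zz(t)|\le Ce^{-ct}|\zz(0)|$. Choose an integer $\tau_{\hat\uu}\ge1$ with $Ce^{-c\tau_{\hat\uu}}\le1/8$. For all equilibria in a neighborhood of $\hat\uu$, the same control gives the factor $1/4$ at time $\tau_{\hat\uu}$. We cover $\E$ by finitely many such neighborhoods, take for $\tau$ a large common multiple of the corresponding times, and repeat the construction on consecutive intervals.
\end{proof}

From now on $\tau$ is fixed.

\begin{lemma}\label{l:step}
There are $C_1>0$ and $\delta_0\in(0,1)$ with the following property. Let $\uu(t)=S(t;\vv,\zeta)$ and $\uu'(t)=S(t;\vv',\zeta+\zeta^\xi)$, where $r=|\vv'-\vv|$ and $\|\xi\|_{L^2(0,\tau;\ell^2)}\le C_0r$. Put $\Lambda=\exp\bigl(C_1\int_0^\tau\Phi(\uu)\dd t\bigr)$.
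\begin{itemize}
\item[\rm(a)] If $\Lambda r\le1$, then $|\uu'(t)-\uu(t)|\le\Lambda r$ on $[0,\tau]$.
\item[\rm(b)] If $\hat\uu\in\E$, $|\vv-\hat\uu|\le2\delta_0$, $r\le\delta_0$, $\sup_{[0,\tau]}\|\zeta\|_1\le\delta_0$ and $\xi=K_{\hat\uu}(\vv'-\vv)$, then $|\uu'(\tau)-\uu(\tau)|\le r/2$.
\end{itemize}
\end{lemma}
\begin{proof}
The difference $\zz=\uu'-\uu$ satisfies $\p_t^2z+\gamma\p_tz-\Delta z=f(u)-f(u')+G\xi$. By \eqref{growth} and the embedding $H^1\subset L^6$,
$$
\|f(u')-f(u)\|\le C(1+\|u\|_1^2+\|u'\|_1^2)\|z\|_1\le C\Phi(\uu)|\zz|
$$
as long as $|\zz|\le2$. Up to that time, the Gronwall lemma gives $|\zz(t)|\le Cr\exp(C\int_0^t\Phi(\uu)\dd s)$. This is at most $\Lambda r\le1$ if $C_1$ is large, because $\Phi\ge1$. So the level $2$ is never reached, and (a) follows.

In case (b), the Lipschitz property of $S$ shows that both trajectories stay within $C\delta_0$ of $\hat\uu$ and that $|\zz(t)|\le Cr$. Hence $\|f(u')-f(u)-f'(\hat u)z\|\le C\delta_0r$. Comparing with \eqref{lin}, we get $|\zz(\tau)|\le(\frac14+C\delta_0)r$. The constants are uniform in $\hat\uu\in\E$, so it remains to take $\delta_0$ small.
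\end{proof}

By \eqref{Phi}, the function $\ln\Phi$ is globally Lipschitz. Decreasing $\delta_0$, we may therefore assume that
\begin{equation}\label{doubling}
\Phi(\uu')\le2\Phi(\uu)\qquad\text{for }|\uu'-\uu|\le\delta_0.
\end{equation}

\subsection{The feedback and the proof of Proposition \ref{p:shadow}}\label{s:feedback}
Fix a finite $\delta_0$-net of $\E$. For $\vv\in\E(\delta_0)$, let $K(\vv)=K_{\hat\uu}$, where $\hat\uu$ is the first point of the net with $|\vv-\hat\uu|\le2\delta_0$. For all other $\vv$, let $K(\vv)=0$.

Given $\vv,\vv'$ and $\zeta$, put $\uu(t)=S(t;\vv,\zeta)$ and $\uu'(t)=S(t;\vv',\zeta+\zeta^\xi)$, and write $\uu_k,\uu_k'$ for their values at time $k\tau$. The control $\xi$ is defined inductively. On the $k$th \emph{step} $[k\tau,(k+1)\tau]$ we set
\begin{equation}\label{feedback}
\xi(k\tau+\cdot)=\begin{cases}K(\uu_k)(\uu'_k-\uu_k)&\text{if }|\uu_k'-\uu_k|\le\delta_0,\\0&\text{otherwise.}\end{cases}
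\end{equation}
We call this step \emph{good} if
$$
\uu_k\in\E(\delta_0)\qquad\text{and}\qquad\sup_{0\le t\le\tau}\|\zeta(k\tau+t)-\zeta(k\tau)\|_1\le\delta_0.
$$
Let $\Lambda_k=\exp\bigl(C_1\int_{k\tau}^{(k+1)\tau}\Phi(\uu)\dd t\bigr)\ge1$. Put $\theta_k=\frac12$ if the step is good and $\theta_k=\Lambda_k$ otherwise, and set
$$
\Theta_n=\prod_{k<n}\theta_k,\qquad\Pi_n=\prod_{k<n}\Lambda_k.
$$
These quantities do not depend on $\vv'$, and $\Theta_n\le\Pi_n$. Suppose that $r=|\vv'-\vv|$ satisfies $r\Lambda_k\Theta_k\le\delta_0$ for all $k<n$. Then Lemma~\ref{l:step} and induction give
\begin{equation}\label{product}
|\uu_k'-\uu_k|\le r\Theta_k\quad(k\le n),\qquad\sup_{[k\tau,(k+1)\tau]}|\uu'-\uu|\le r\Lambda_k\Theta_k\quad(k<n).
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:shadow}]
We use this construction with $\zeta=\zeta^\ph$. By \eqref{bounded}, all the $\Lambda_k$ are bounded by a number $\bar\Lambda=\bar\Lambda(R,M)$. The increments of $\zeta^\ph$ on a step are bounded by a constant times the $L^2$-norm of $\ph$ on that step. Together with Lemma~\ref{l:visits}, this shows that the number of steps which are not good is at most some $n_1=n_1(R,M)$. Hence $\Theta_k\le(2\bar\Lambda)^{n_1}2^{-k}$. If $r\bar\Lambda(2\bar\Lambda)^{n_1}\le\delta_0$, then \eqref{product} holds for all $n$. Moreover, $\|\xi\|_{L^2}^2\le C_0^2r^2\sum_k\Theta_k^2\le Cr^2$. Thus $\ph'=\ph+\xi$ has the required properties.
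\end{proof}

Applying the proposition to a constant trajectory, we find $r_0,C,c>0$ such that for any $\hat\uu\in\E$ and $\vv\in B(\hat\uu,r_0)$ there is a control $\ph$ with
\begin{equation}\label{hold}
J(\ph)\le C|\vv-\hat\uu|^2,\qquad|S^\ph(t;\vv)-\hat\uu|\le Ce^{-ct}\quad\text{for }t\ge0.
\end{equation}

\subsection{The quasipotential and the minimal sets}
\begin{lemma}\label{l:V}
\begin{itemize}
\item[\rm(a)] The function $V$ satisfies the triangle inequality, and $\cE(\uu)\le\cE(\vv)+CV(\vv,\uu)$. If $V(\vv,\uu)<\infty$, then $\uu\in\cR(\vv)$.
\item[\rm(b)] The function $V$ is lower semicontinuous on $\h\times\h$.
\item[\rm(c)] We have $V=0$ on $\E_i\times\E_i$. If $\hat\uu\in\E\cap\cR(\vv)$, then $V(\vv,\hat\uu)<\infty$.
\item[\rm(d)] Every invariant set contains an equilibrium and a minimal set, and it contains each $\E_i$ that it meets. The minimal sets are finite in number and pairwise disjoint.
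\end{itemize}
\end{lemma}
\begin{proof}
(a) A control which steers $\uu_2$ into $B(\uu_3,\eta)$ does the same for a neighborhood of $\uu_2$. This neighborhood can be reached from $\uu_1$ with action at most $V(\uu_1,\uu_2)+\eta$, which gives the triangle inequality. The energy inequality follows from \eqref{energy}, and the last claim from the definitions.

(b) Let $\vv_n\to\vv$, $\uu_n\to\uu$ and $V(\vv_n,\uu_n)\to m<\infty$. Choose $\ph_n$ and $t_n$ with $\limsup J(\ph_n)\le m$ and $S^{\ph_n}(t_n;\vv_n)\to\uu$. Proposition~\ref{p:shadow} gives controls $\ph_n'$ with $\|\ph_n'-\ph_n\|_{L^2}\to0$ and $S^{\ph_n'}(t_n;\vv)\to\uu$. Hence $V(\vv,\uu)\le m$.

(c) By \eqref{hold}, $V(\vv,\hat\uu)\le C|\vv-\hat\uu|^2$ for $\hat\uu\in\E$ and $\vv\in B(\hat\uu,r_0)$. This implies the second claim. For the first, we sum this inequality along a partition of a rectifiable curve in $\E_i$ and let the mesh tend to zero.

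(d) By Lemma~\ref{l:visits} and the compactness of $\E$, any unperturbed trajectory has a limit point in $\E$. So an invariant set $\cY$ contains an equilibrium. By (a) and (c), it contains each $\E_i$ that it meets. Among the finitely many sets $\cR(\hat\uu_i)$ contained in $\cY$, choose one which is minimal under inclusion. Any invariant subset of it contains some $\cR(\hat\uu_j)$ and so coincides with it. Thus $\cY$ contains a minimal set, and each minimal set is one of the $\cR(\hat\uu_i)$. Distinct minimal sets are disjoint, since a non-empty intersection of invariant sets is invariant.
\end{proof}

\begin{lemma}\label{l:irred}
Let $\hat\uu\in\E$ and $\es,r,R>0$.
\begin{itemize}
\item[\rm(a)] If $\hat\uu\in\cR(\vv)$, then $P_t(\vv,B(\hat\uu,r))>0$ for all large $t$.
\item[\rm(b)] If $\cY$ is invariant and $\hat\uu\in\cR(\vv)$ for every $\vv\in\cY$, then for all large $t$ we have $\inf_{\vv\in\cY\cap B_R}P_t(\vv,B(\hat\uu,r))>0$.
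\end{itemize}
\end{lemma}
\begin{proof}
We first check that the initial points in question can be steered into $B(\hat\uu,r_0)$ in bounded time and with bounded action. In case (a) this is clear. In case (b), compactness shows that finitely many controls do this for all points of an open set $O\supset\E\cap\cY$. For small $\delta$ we have $\E(\delta)\cap\cY\subset O$. By Lemma~\ref{l:visits}, the unperturbed trajectories issued from $\cY\cap B_R$ enter $\E(\delta)\cap\cY$ in bounded time.

Using \eqref{hold}, we now find $M$ and $t_0$ such that for each $\vv$ in question there is $\ph$ with $J(\ph)\le M$ and $S^\ph(t;\vv)\in B(\hat\uu,r/2)$ for all $t\ge t_0$. Fix $t\ge t_0$. By the Lipschitz property of $S$ and the Cameron--Martin formula, there is $\sigma>0$, independent of $\vv$, such that
$$
P_t(\vv,B(\hat\uu,r))\ge\pp\Bigl(\sup_{[0,t]}\|\zeta^\es-\zeta^\ph\|_1<\sigma\Bigr)\ge e^{-M/\es}\,\pp\Bigl(\sup_{[0,t]}\|\zeta^\es\|_1<\sigma\Bigr)>0.
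$$
\end{proof}

\section{Stationary measures and mixing}\label{s:3}
In this section we prove assertion (i) of Theorem~\ref{t:main}. The new point is Lemma~\ref{l:mean}. The passage from there to mixing follows \cite{HM08,HMS}.

\subsection{Contraction in the mean}
We use the construction of Section~\ref{s:feedback} with $\zeta=\zeta^\es$. Let $\eta_0=8C_1/\alpha$ and $w=\exp(\eta_0\Phi)\ge1$. By \eqref{expmoment} with $\eta=2\eta_0$, there is $L\ge1$ such that
\begin{equation}\label{crude}
\bigl(\e\,[w(\uu_n)\Pi_n]^2\bigr)^{1/2}\le L^nw(\vv)^{1/2}
\end{equation}
for all $n\ge1$, $\vv\in\h$ and $0\le\es\le\min(1,\varkappa/(2\eta_0))$.

\begin{lemma}\label{l:mean}
There are $N\ge1$ and $\es_0>0$ such that $\e\,[w(\uu_N)\Theta_N]\le\frac14w(\vv)$ for all $\vv\in\h$ and $\es\le\es_0$.
\end{lemma}
\begin{proof}
{\it Step 1: The unperturbed flow.} We mark the quantities corresponding to $\es=0$ by the superscript $0$, with one modification: we set $\theta_k^0=\frac12$ if $\uu_k^0\in\E(\delta_0/2)$, and $\theta^0_k=\Lambda^0_k$ otherwise. By \eqref{crude},
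$$
w(\uu^0_{k+1})\Lambda^0_k\le L\,w(\uu^0_k)^{1/2}.
$$
As long as $\uu_k^0$ is outside the bounded set $Q=\{w\le4L^2\}$, this gives $w(\uu^0_{k+1})\theta^0_k\le\frac12w(\uu^0_k)$. Once the sequence enters $Q$, it stays there, and $\Lambda^0_k\le2L^2$. From then on, by Lemma~\ref{l:visits}, we have $\theta_k^0=\frac12$ with at most $n_0$ exceptions, where $n_0$ does not depend on $\vv$. Therefore
$$
w(\uu^0_n)\Theta^0_n\le(4L^2)^{n_0+1}2^{-n}w(\vv)\qquad\text{for all }n\ge1,\ \vv\in\h.
$$
We fix $N$ so that $(4L^2)^{n_0+1}2^{-N}\le\frac18$.

\medskip
{\it Step 2: Small noise.} If $w(\vv)\ge16L^{2N}$, the assertion follows from \eqref{crude}. The remaining points $\vv$ form a bounded set. Let $\Omega_\sigma=\{\sup_{[0,N\tau]}\|\zeta^\es\|_1\le\sigma\}$, where $\sigma\le\delta_0/2$. On this event $|\uu(t)-\uu^0(t)|\le C\sigma$ for $t\le N\tau$. If $\sigma$ is small, each step $k<N$ with $\uu_k^0\in\E(\delta_0/2)$ is therefore good, while for the other steps $\theta_k\le\Lambda_k\le\Lambda_k^0+C\sigma$. So we can fix $\sigma$, uniformly in $\vv$, such that
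$$
w(\uu_N)\Theta_N\le\tfrac18w(\vv)+\tfrac1{16}\qquad\text{on }\Omega_\sigma.
$$
By \eqref{crude}, the complement of $\Omega_\sigma$ contributes at most $4L^{2N}\pp(\Omega_\sigma^c)^{1/2}$ to the expectation. This is less than $\frac1{16}$ for small $\es$. Since $w\ge1$, the lemma follows.
\end{proof}

We take $\es_0$ so small that \eqref{crude} also holds, put $T=N\tau$, and fix $\es\in(0,\es_0]$ for the rest of this section.

\subsection{A contracting distance}
For $A\ge1$, define
$$
\varrho(\uu,\uu')=\inf\int_0^1w(\zz(s))\,|\dot\zz(s)|\dd s,\qquad d=\min(1,A\varrho),
$$
where the infimum is over piecewise $C^1$ curves in $\h$ joining $\uu$ and $\uu'$. The metric $d$ generates the topology of $\h$, and $d(\uu,\uu')\ge\min(1,|\uu-\uu'|)$. Let $\mathrm{Lip}_d$ be the set of functions $\chi:\h\to\rr$ such that $|\chi(\uu)-\chi(\uu')|\le d(\uu,\uu')$.

\begin{lemma}\label{l:contract}
If $A=A(\es)$ is large enough, then for all $\chi\in\mathrm{Lip}_d$ and $n\ge1$
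\begin{equation}\label{contract}
|P_{nT}\chi(\vv)-P_{nT}\chi(\vv')|\le\min\bigl(1,\tfrac12A\varrho(\vv,\vv')\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Let $r=|\vv'-\vv|$, and let $\xi$ be the control \eqref{feedback}. It is adapted, and its $L^2$-norm on each step is at most $C_0\delta_0$. On the event $\{r\Pi_N\le\delta_0\}$, inequalities \eqref{product} hold with $n=N$. Hence, both on this event and on its complement,
$$
\int_0^T|\xi|^2\dd t\le NC_0^2r^2\Pi_N^2.
$$
By the Girsanov theorem and the Pinsker inequality, the total variation distance between the laws of $\zeta^\es+\zeta^\xi$ and $\zeta^\es$ on $[0,T]$ is at most $\bigl(\frac1{4\es}\e\int_0^T|\xi|^2\dd t\bigr)^{1/2}$; see \cite[Appendix~A]{BKS}. The oscillation of $\chi$ is at most $1$, so \eqref{crude} gives
$$
|P_T\chi(\vv')-\e\chi(\uu'_N)|\le C_2\,\es^{-1/2}\,r\,w(\vv).
$$

Next, $\pp(r\Pi_N>\delta_0)=O(r^2)$ as $r\to0$, by \eqref{crude}. On the event $\{r\Pi_N\le\delta_0\}$, it follows from \eqref{product} and \eqref{doubling} that
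$$
r^{-1}|\chi(\uu_N')-\chi(\uu_N)|\le A\,\Theta_N\sup\{w(\zz):|\zz-\uu_N|\le r\Pi_N\}\le A\,\Pi_Nw(\uu_N)^2.
$$
The last expression is integrable by \eqref{crude}. Dominated convergence and Lemma~\ref{l:mean} now yield
$$
\limsup_{\vv'\to\vv}\frac{|P_T\chi(\vv')-P_T\chi(\vv)|}{|\vv'-\vv|}\le\bigl(C_2\es^{-1/2}+\tfrac14A\bigr)w(\vv)\le\tfrac12Aw(\vv),
$$
provided that $A\ge4C_2\es^{-1/2}$. Integrating along curves, we obtain \eqref{contract} for $n=1$. In particular, $P_T$ preserves $\mathrm{Lip}_d$, which gives \eqref{contract} for all $n$.
\end{proof}

\subsection{Proof of assertion (i)}
{\it Step 1: Mixing.} Let $\cY$ be an invariant set containing only one minimal set $\cX$; for instance, $\cY=\cX$. Take $\hat\uu\in\E\cap\cX$. By Lemma~\ref{l:V}(d), $\hat\uu\in\cR(\vv)$ for every $\vv\in\cY$. We repeat the short argument of the weak Harris theorem \cite{HMS}.

Let $C_*$ be the constant in \eqref{moment}, and let $P=P_{nT}$ with $n$ large. Then $P\Phi\le\frac18\Phi+C_*$. For $\vv,\vv'\in\cY$, write $s=\Phi(\vv)+\Phi(\vv')$, and let $(\zz,\zz')$ be a coupling of $P(\vv,\cdot)$ and $P(\vv',\cdot)$ which minimizes $\e\,d(\zz,\zz')$. By \eqref{contract} and Kantorovich duality,
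$$
\e\,d(\zz,\zz')\le\tfrac12d(\vv,\vv')\qquad\text{if }d(\vv,\vv')<1.
$$
Choose $r$ so that $B(\hat\uu,r)$ has $d$-diameter at most $\frac12$. Comparing with the independent coupling and using Lemma~\ref{l:irred}(b), we can fix $n$ and $p\in(0,1)$ such that
$$
\e\,d(\zz,\zz')\le1-p\qquad\text{if }s\le8C_*.
$$
Put $\sigma=p/(6C_*)$ and $\tilde d(\vv,\vv')=\bigl(d(\vv,\vv')(1+\sigma s)\bigr)^{1/2}$. By the Cauchy--Schwarz inequality,
$$
\bigl(\e\,\tilde d(\zz,\zz')\bigr)^2\le\e\,d(\zz,\zz')\,\bigl(1+\tfrac18\sigma s+2\sigma C_*\bigr).
$$
If $d(\vv,\vv')<1$, the right-hand side is at most $\frac23\tilde d(\vv,\vv')^2$. If $d(\vv,\vv')=1$, it is at most $1-p/2$ for $s\le8C_*$, and at most $1+\sigma s/2$ for $s\ge8C_*$. So there is $q<1$ such that $\e\,\tilde d(\zz,\zz')\le q\,\tilde d(\vv,\vv')$ in all cases. Since $d\le\tilde d$, induction gives
$$
|P^m\chi(\vv)-P^m\chi(\vv')|\le q^m\tilde d(\vv,\vv')\qquad\text{for }\chi\in\mathrm{Lip}_d,\quad\vv,\vv'\in\cY.
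$$
Integrating in $\vv'$ against $P_t(\vv,\cdot)$ and using \eqref{moment}, we get
$$
|P_{mnT}\chi(\vv)-P_{mnT+t}\chi(\vv)|\le Cq^m\Phi(\vv)\qquad\text{for all }t\ge0.
$$
Thus $P_t(\vv,\cdot)$ converges exponentially fast in the dual-Lipschitz metric as $t\to\infty$, and the limit $\mu^\es_\cX$ does not depend on $\vv\in\cY$. It is carried by $\cX$, it is stationary by the Feller property, and there is no other stationary measure on $\cY$. This proves \eqref{mixing}. If $\cX$ is the only minimal set, we can take $\cY=\h$.

\medskip
{\it Step 2: There are no other stationary measures.} Let $\chi(\vv)$ be the $d$-distance from $\vv$ to the union of the minimal sets. Then $\chi\in\mathrm{Lip}_d$, and $P_{nT}\chi$ vanishes on this union. By \eqref{contract}, $P_{nT}\chi\le\chi$ everywhere, and $P_{nT}\chi\le\chi/2$ where $\chi<1$. If $\chi(\vv)=1$, then $P_{nT}\chi(\vv)<1$ for large $n$, by Lemmas~\ref{l:V}(d) and~\ref{l:irred}(a). Any stationary measure $\mu$ satisfies $\int(\chi-P_{nT}\chi)\dd\mu=0$ for all $n$, and hence $\chi=0$ almost everywhere with respect to $\mu$. The minimal sets are disjoint and invariant, so the restriction of $\mu$ to each $\cX$ is stationary. By Step~1, it is a multiple of $\mu^\es_\cX$. \qed

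\section{Large deviations}\label{s:4}
We prove Proposition~\ref{p:balance} and then assertion (iii) of Theorem~\ref{t:main}. Let $\uu^\es(t)=S(t;\uu^\es(0),\zeta^\es)$ be a stationary solution, with $\uu^\es(0)$ of law $\mu^\es=\mu^\es_\cX$ and independent of $\zeta^\es$. By Schilder's theorem \cite[Chapter~12]{DPZ}, $\zeta^\es$ satisfies the LDP in $C(0,T;H^1_0)$ for each $T>0$, with rate function $\zeta\mapsto\min\{J(\ph):\zeta=\zeta^\ph\text{ on }[0,T]\}$.

\subsection{Extraction of a subsequence}
Fix $M,\delta>0$. By \eqref{tail}, there is $R$ such that $\mu^\es(B_R^c)\le e^{-M/\es}$. By Lemma~\ref{l:compact}, there are a compact set $\cK$ and a time $T$ such that $\dist(S^\ph(T;\vv),\cK)<\delta/2$ whenever $\vv\in B_R$ and $J(\ph)\le M$. By the Lipschitz property of $S$, there is $\sigma>0$ such that $\dist(S(T;\vv,\zeta),\cK)<\delta$ if $\vv\in B_R$ and $\zeta$ lies in the open $\sigma$-neighborhood $O$ of $\{\zeta^\ph:J(\ph)\le M\}$ in $C(0,T;H^1_0)$. Stationarity gives
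$$
\mu^\es\{\dist(\cdot,\cK)\ge\delta\}\le\mu^\es(B_R^c)+\pp(\zeta^\es\notin O),
$$
and \eqref{tight} follows from Schilder's theorem. By the criterion of Section~\ref{s:facts}, any sequence $\es_n\to0$ has a subsequence along which $(\mu^\es)$ satisfies the LDP with a rate function $I$. All limits in $\es$ below are taken along it. Since $\cX$ is closed, $I=\infty$ outside $\cX$.

By independence and the contraction principle, for each $T$ the process $\uu^\es$ satisfies the LDP in $C(0,T;\h)$ with rate function
\begin{equation}\label{path}
\uu(\cdot)\mapsto I(\uu(0))+\min\{J(\ph):\uu(\cdot)=S^\ph(\cdot;\uu(0))\text{ on }[0,T]\}.
\end{equation}
Since $\uu^\es(T)$ has law $\mu^\es$, one more contraction gives
\begin{equation}\label{fixed}
I(\uu)=\min\{I(\vv)+J(\ph):S^\ph(T;\vv)=\uu\}\qquad\text{for every }T>0.
\end{equation}
In both formulas, the minimum of the empty set is $\infty$.

\subsection{Proof of relation \eqref{repr}}
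From \eqref{fixed} and the lower semicontinuity of $I$, we get
\begin{equation}\label{sub}
I(\uu)\le I(\vv)+V(\vv,\uu)\qquad\text{for all }\uu,\vv\in\h.
\end{equation}
In particular, $I$ is constant on each $\E_i$.

Conversely, let $I(\uu)=m<\infty$ and $\delta>0$. Choose $R$ with $\{I\le m\}\subset B_R$, and let $n_0$ be given by Lemma~\ref{l:visits} for $R$, $m+1$ and $\delta$. Take a minimizing pair $(\vv,\ph)$ in \eqref{fixed} with $T=n_0\tau$. For some $k\le n_0$, the point $\zz_\delta=S^\ph(k\tau;\vv)$ lies in $\E(\delta)$. Splitting the action at time $k\tau$ and using \eqref{sub}, we obtain
$$
I(\zz_\delta)+V(\zz_\delta,\uu)\le I(\vv)+J(\ph)=m.
$$
As $\delta\to0$, the points $\zz_\delta$ accumulate at a point of some $\E_i$. By the lower semicontinuity of $I$ and $V$, we have $I(\hat\uu_i)+V(\hat\uu_i,\uu)\le m$. In particular, $I(\hat\uu_i)<\infty$, so that $i\in\cC$. This proves the first relation in \eqref{repr}. The second follows because $\min I=0$. Finally, all the $I_i$ with $i\in\cC$ are finite, by \eqref{sub} and Lemma~\ref{l:V}(c).

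\subsection{Proof of relation \eqref{balance}}
Denote the left- and right-hand sides of \eqref{balance} by $a$ and $b$. By symmetry, it suffices to show that $b\le a$.

\medskip
{\it Step 1: An exact identity.} Let $U$ and $U'$ be the open $\delta$-neighborhoods of $\bigcup_{i\in\cA}\E_i$ and $\bigcup_{j\in\cB}\E_j$. We take $\delta<1$ so small that $U\cap U'=\varnothing$ and $\E(\delta)\cap\cX\subset U\cup U'$. Extend $Z_k=\uu^\es(k\tau)$ to a stationary sequence indexed by $k\in\mathbb Z$. Let $\Gamma_k$ be the event that the sequence $(Z_l)_{l\le k}$ visits $U\cup U'$ and that its last visit is to $U$. The probability of $\Gamma_k$ does not depend on $k$. Hence
\begin{equation}\label{flux}
\pp(\Gamma_0\setminus\Gamma_n)=\pp(\Gamma_n\setminus\Gamma_0)\qquad\text{for all }n\ge1.
\end{equation}

{\it Step 2: Lower bound for the left-hand side.} Let $i\in\cA$ and $j\in\cB$ satisfy $I_i+V_{ij}=a$. There is a control of action at most $V_{ij}+\delta$ which steers $\hat\uu_i$ into $U'$. By waiting at $\hat\uu_i$ first, we can assume that the arrival time is $n\tau$ for an integer $n$, which we now fix. The event $\Gamma_0\setminus\Gamma_n$ contains $\{Z_0\in U,\,Z_n\in U'\}$. The LDP with rate function \eqref{path} gives
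\begin{equation}\label{fluxlow}
\liminf\es\ln\pp(\Gamma_0\setminus\Gamma_n)\ge-(a+\delta).
\end{equation}

{\it Step 3: Upper bound for the right-hand side.} On $\Gamma_n\setminus\Gamma_0$, the sequence visits $U$ at some time $l\in[1,n]$, and its last visit to $U\cup U'$ up to time $0$, if there is one, is to $U'$. Since $Z_k\in\cX$ almost surely, for any $m\ge1$ we have
$$
\pp(\Gamma_n\setminus\Gamma_0)\le\pp\bigl(Z_k\notin\E(\delta)\text{ for }-m\le k\le0\bigr)+\sum_{k=-m}^0\sum_{l=1}^n\pp(Z_k\in\overline{U'},\,Z_l\in\overline U).
$$
All these events correspond to closed sets of trajectories. The set $\{I\le a+1\}$ is bounded. So Lemma~\ref{l:visits} gives $m$ such that the function \eqref{path} exceeds $a+1$ on the first of these sets. On each of the others it is at least
$$
b_\delta=\inf\{I(\vv)+V(\vv,\uu):\vv\in\overline{U'},\ \uu\in\overline U\}.
$$
Therefore $\limsup\es\ln\pp(\Gamma_n\setminus\Gamma_0)\le-\min(a+1,b_\delta)$. Comparing this with \eqref{flux} and \eqref{fluxlow}, we get $b_\delta\le a+\delta$. Since $\E$ is compact and $I$ and $V$ are lower semicontinuous, $\liminf_{\delta\to0}b_\delta\ge b$. Hence $b\le a$. This completes the proof of Proposition~\ref{p:balance}, and so of assertion (ii). \qed

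\subsection{Proof of assertion (iii)}
We now know that $I=\cV_\cX$ and $I_i=W_i-\min_{j\in\cC}W_j$. Let $i\in\cC$ be such that $I_i=0$, and let $r>0$ be smaller than the distances between the sets $\E_j$. We claim that there is $\sigma>0$ such that no controlled trajectory with action at most $\sigma$, issued from the $\sigma$-neighborhood of $\E_i$, leaves the $r$-neighborhood of $\E_i$. The claim shows that $\E_i$ is Lyapunov stable and that $V(\hat\uu_i,\uu)>0$ for $\uu\notin\E_i$. In view of \eqref{repr}, this is assertion (iii).

Suppose that the claim is false. Then there are points $\zz_n=S^{\ph_n}(t_n;\vv_n)$ with
$$
\dist(\zz_n,\E_i)=r,\qquad\dist(\vv_n,\E_i)\to0,\qquad J(\ph_n)\to0.
$$
By continuity of $S$, we have $t_n\to\infty$. By Lemma~\ref{l:compact}, a subsequence of $(\zz_n)$ converges to a point $\zz\notin\E$. Lemma~\ref{l:V} gives $V(\hat\uu_i,\zz)=0$ and $\cE(\zz)\le\cE(\hat\uu_i)$. The unperturbed trajectory issued from $\zz$ loses energy and has a limit point in some $\E_j$. By Lemma~\ref{l:V}, $\cE$ is constant on $\E_j$. Hence the set
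$$
\cB=\{j\in\cC:\ V_{ij}=0,\ \cE(\hat\uu_j)<\cE(\hat\uu_i)\}
$$
is non-empty. Put $\cA=\cC\setminus\cB$. Since $i\in\cA$, the left-hand side of \eqref{balance} is zero. On the other hand, if $j\in\cB$ and $V_{jk}=0$, then $k\in\cB$ by Lemma~\ref{l:V}(a). So the right-hand side of \eqref{balance} is positive. This contradiction completes the proof of Theorem~\ref{t:main}. \qed

\section{Proof of Proposition \ref{p:verify}}\label{s:5}
We use the unique continuation property in the following form: if $u$ is bounded, an eigenfunction of $\cL_u$ cannot vanish on a non-empty open subset of $D$. Eigenfunctions are continuous, so their zero sets are nowhere dense.

\subsection{Generic stabilizability}\label{s:generic}
Consider the map $\cN(u)=-\Delta u+f(u)$ from $H^2\cap H^1_0$ to $L^2$. It is of class $C^1$, and its derivative $\cL_u$ is a Fredholm operator of index zero. It is also proper. Indeed, if $\cN(u_n)$ converges, then $(u_n)$ is bounded in $H^1$ by \eqref{diss}, and hence in $H^2$ by \eqref{growth}. So $(f(u_n))$ is precompact in $L^2$, and $(u_n)$ is precompact in $H^2$. In particular, $\E=\cN^{-1}(h)\times\{0\}$ is compact.

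Let us prove (a). Let $g$ be a non-zero function among the $g_j$. We call $u$ \emph{admissible} if $\cL_u$ is invertible, its negative eigenvalues are simple, and the corresponding eigenfunctions are not orthogonal to $g$. Admissible functions form an open set. By properness, so do the functions $h$ all of whose preimages are admissible. For such $h$, the set $\E$ is finite and (S) holds. It remains to prove that they are dense.

\medskip
{\it Step 1: Reduction.} By the Sard--Smale theorem, the regular values of $\cN$ are dense. The preimage of a small neighborhood of a regular value is a finite union of open sets, each of which is mapped diffeomorphically onto that neighborhood. A finite intersection of open dense sets is dense. So it suffices to approximate any $u$ with invertible $\cL_u$ by admissible functions. Small perturbations of such a $u$ do not change the number of negative eigenvalues, counted with multiplicity.

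Take $x_0\in D$ in the support of $g$. Adding a small bump to $u$, we can assume that $f''(u(x_0))\ne0$. Let $B\Subset D$ be a ball about $x_0$ such that $f''(u)\ne0$ on $\overline B$; this property persists under small perturbations. We shall replace $u$ by $u+tz$ with $z\in C_0^\infty(B)$ and $t$ small. The potential then changes by $tf''(u)z+o(t)$ in $L^\infty$.

\medskip
{\it Step 2: Simplicity.} This step is classical; cf.\ \cite{Alb}. Let $\psi_1,\psi_2$ be orthonormal eigenfunctions with the same negative eigenvalue. By unique continuation, we can choose $z$ with $\int f''(u)z\psi_1\psi_2\dd x\ne0$. Then the quadratic form $\int f''(u)z\psi^2\dd x$ is not a multiple of $\|\psi\|^2$ on the eigenspace, so the eigenvalue splits at first order in $t$. After finitely many such perturbations, all negative eigenvalues are simple.

\medskip
{\it Step 3: Non-orthogonality.} Let $\psi$ be a normalized eigenfunction with a simple eigenvalue $\mu<0$, and suppose that $(\psi,g)=0$. Then there is $p\in H^2\cap H^1_0$ with $(\cL_u-\mu)p=g$ and $(p,\psi)=0$. Differentiating the perturbed eigenvalue equation at $t=0$, we get $(\cL_u-\mu)\dot\psi=(\dot\mu-f''(u)z)\psi$. Hence
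$$
(\dot\psi,g)=\bigl((\cL_u-\mu)\dot\psi,p\bigr)=-\int_Bf''(u)\,z\,\psi\,p\dd x.
$$
If this vanished for all $z$, then $\psi p=0$ on $B$. By unique continuation, we would have $p=0$ on $B$, and so $g=0$ on $B$, contrary to the choice of $x_0$. Thus an arbitrarily small perturbation makes $(\psi,g)\ne0$. Treating the negative eigenvalues one after another, we obtain an admissible function.

\medskip
{\it Step 4: The space $H^1_0$.} Let $u^0\in H^2\cap H^1_0$ solve $\Delta u^0=f(0)$, and let $Y=\{y\in H^1_0:\Delta y\in H^1_0\}$. We have $\cN(u^0+y)=-\Delta y+f(u^0+y)-f(0)$. So $\cN^{-1}(H^1_0)=u^0+Y$, and $\cN:u^0+Y\to H^1_0$ is again a proper $C^1$ Fredholm map of index zero. Since $C_0^\infty(D)\subset Y$, Steps 1--3 apply without change. \qed

\subsection{Analytic nonlinearities and localized noise}
If $f$ is real-analytic, so is $\cN$. By the Lyapunov--Schmidt reduction, $\E$ is locally the image of a finite-dimensional real-analytic set under an analytic embedding. Every point of a real-analytic set is joined to all nearby points of the set by rectifiable curves lying in it \cite[\S6]{BM}. Hence the classes of points of $\E$ which can be joined by rectifiable curves in $\E$ are relatively open. By compactness, they are finite in number and compact. This is (F). Under the second hypothesis of (b), an eigenfunction with $G^*\psi=0$ would vanish on $\omega$, which is impossible. This is (S). \qed

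\subsection{Convexification by an oscillating control}
To prove (c), it suffices to find a point which belongs to $\cR(\vv)$ for every $\vv\in\h$. Let $g=g_j$ be as in (c); it is a bounded function.

\medskip
{\it Step 1: The averaged equation.} For $R>0$, put
$$
\bar f(x,y)=\frac1{2R}\int_{-R}^Rf(y+ag(x))\dd a,\qquad\bar F(x,y)=\int_0^y\bar f(x,y')\dd y',
$$
and consider the equation
\begin{equation}\label{averaged}
\p_t^2z+\gamma\p_tz-\Delta z+\bar f(x,z)=h.
\end{equation}
By \eqref{onesided}, for almost every $x$ we have
$$
\p_y\bar f=\frac{f(y+R|g|)-f(y-R|g|)}{2R|g|}\ge-\kappa-q_R(x),\qquad q_R=C\min\Bigl(1,\frac1{2R|g|}\Bigr).
$$
Since $g\ne0$ almost everywhere, $q_R\to0$ in $L^{3/2}$ as $R\to\infty$. By the Poincar\'e and Sobolev inequalities, we can therefore fix $R$ so that the functional
$$
U(z)=\tfrac12\|z\|_1^2+\int_D\bar F(x,z)\dd x-(h,z)
$$
is strongly convex on $H^1_0$. Let $z_*$ be its minimizer. For small $\sigma>0$, the function
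$$
\Psi=U(z)-U(z_*)+\tfrac12\|\dot z\|^2+\sigma(z-z_*,\dot z)+\tfrac{\sigma\gamma}2\|z-z_*\|^2
$$
is comparable to $U(z)-U(z_*)+\|\dot z\|^2$, which dominates a multiple of $|[z-z_*,\dot z]|^2$. Along solutions of \eqref{averaged}, convexity gives
$$
\dot\Psi=-(\gamma-\sigma)\|\dot z\|^2-\sigma\langle U'(z),z-z_*\rangle\le-c\Psi.
$$
So every solution of \eqref{averaged} is global and converges to $[z_*,0]$ in $\h$.

\medskip
{\it Step 2: Approximation.} Fix $\vv\in\h$ and $T>0$, and let $\zz=[z,\dot z]$ be the solution of \eqref{averaged} issued from $\vv$. By Step~1, it remains to show that $\zz(T)\in\cR(\vv)$.

Let $a_0$ be the $1$-periodic function equal to $R(2t-1)$ on $[0,1)$. Choose $a_n\in C_0^\infty(0,T)$ with $|a_n|\le R$ and $\|a_n-a_0(n\,\cdot)\|_{L^1(0,T)}\to0$. Let $\ph_n$ be the control whose $j$th component is $\ddot a_n+\gamma\dot a_n$ and whose other components vanish. We write the corresponding solution issued from $\vv$ as $z_n+a_ng$. Then $\zz_n=[z_n,\dot z_n]$ satisfies $\zz_n(0)=\vv$, $\zz_n(T)=S^{\ph_n}(T;\vv)$, and
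$$
\p_t^2z_n+\gamma\p_tz_n-\Delta z_n+f(z_n+a_ng)=h+a_n\Delta g.
$$
Let $\Sigma(t)$ be the group of the linear damped wave equation in $\h$. The function
$$
Q(s,a)=\Sigma(-s)\bigl[0,\ a\Delta g-f(z(s)+ag)+\bar f(\cdot,z(s))\bigr]
$$
is continuous from $[0,T]\times[-R,R]$ to $\h$ and has zero mean in $a$. Since $a_0$ takes its values with the uniform distribution,
$$
\epsilon_n=\sup_{t\le T}\Bigl|\int_0^tQ(s,a_n(s))\dd s\Bigr|\to0.
$$
As long as $|\zz_n-\zz|\le1$, the Duhamel formula gives
$$
|\zz_n(t)-\zz(t)|\le\epsilon_n+C\int_0^t|\zz_n-\zz|\dd s.
$$
By the Gronwall lemma, $\zz_n(T)\to\zz(T)$. This proves (c). \qed

\section{Appendix}
The results of this section use only \eqref{growth} and \eqref{diss}.

\subsection{A priori estimates}
For $a\ge0$ and $\uu=[u,v]$, put $\cE_a(\uu)=\cE(\uu)+a(u,v)+\frac{a\gamma}2\|u\|^2$. Multiplying the controlled equation by $\dot u+au$, we get
\begin{equation}\label{identity}
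\frac{\mathrm d}{\mathrm dt}\cE_a=-(\gamma-a)\|\dot u\|^2-a\|u\|_1^2-a(f(u)-h,u)+(G\ph,\dot u+au).
\end{equation}
The case $a=0$ gives
\begin{equation}\label{energy}
\frac{\mathrm d}{\mathrm dt}\cE\le-\frac\gamma2\|\dot u\|^2+C|\ph|^2.
\end{equation}

\begin{lemma}\label{l:apriori}
The solution $S(t;\vv,\zeta)$ is defined for all $t\ge0$. For each $T$, the map $(\vv,\zeta)\mapsto S(\cdot;\vv,\zeta)\in C(0,T;\h)$ is Lipschitz on bounded subsets of $\h\times C(0,T;H^1_0)$. Moreover, there are $\alpha,\varkappa,C,C_*>0$ and a function $\Phi=\cE_\alpha+\mathrm{const}$ such that
\begin{equation}\label{Phi}
1+\tfrac14|\uu|^2\le\Phi(\uu)\le C(1+|\uu|^4),\qquad|\nabla\Phi(\uu)|\le C\Phi(\uu),
\end{equation}
and the following estimates hold. If $\uu(t)=S^\ph(t;\vv)$ with $\vv\in B_R$ and $J(\ph)\le M$, then
\begin{equation}\label{bounded}
\sup_{t\ge0}\Phi(\uu(t))+\int_0^\infty\|\dot u\|^2\dd t\le C(R,M).
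\end{equation}
If $\uu(t)=S(t;\vv,\zeta^\es)$ with $0\le\es\le1$, then
\begin{gather}
\e\,\Phi(\uu(t))\le e^{-\alpha t}\Phi(\vv)+C_*,\label{moment}\\
\e\exp\Bigl(\eta\Phi(\uu(t))+\frac{\eta\alpha}8\int_0^t\Phi(\uu)\dd s\Bigr)\le\exp\Bigl(\frac\eta2\Phi(\vv)+C\eta t\Bigr),\label{expmoment}
\end{gather}
where \eqref{expmoment} is valid for $t\ge2/\alpha$, $\eta>0$ and $\eta\es\le\varkappa$. For $0<\es\le1$, any stationary measure $\mu$ satisfies
\begin{equation}\label{tail}
\mu(B_R^c)\le\exp\bigl(-\varkappa(R^2/4-C)/\es\bigr).
\end{equation}
\end{lemma}
\begin{proof}
{\it Step 1: The function $\Phi$.} By \eqref{diss}, $\cE\ge\frac13|\uu|^2-C$. Choose $\alpha\in(0,\gamma/2]$ so that $|\cE_\alpha-\cE|\le\frac1{12}|\uu|^2$. With a suitable additive constant, we get the two-sided bound in \eqref{Phi}. By \eqref{diss} again,
\begin{equation}\label{drift}
-(\gamma-\alpha)\|v\|^2-\alpha\|u\|_1^2-\alpha(f(u)-h,u)\le-\alpha\cE-\tfrac\alpha4|\uu|^2+C\le-\alpha\Phi+C.
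\end{equation}

To estimate $\nabla\Phi$, consider the non-negative function $p(y)=F(y)+\nu y^2+C$. By \eqref{growth}, for $|k|\le1+|y|$ we have
$$
0\le p(y+k)\le p(y)+p'(y)k+C'(1+|y|)^2k^2.
$$
If $C'$ is large, we may take $k=-p'(y)/(2C'(1+|y|)^2)$. This gives $|p'(y)|\le C(1+|y|)\sqrt{p(y)}$. Since $\int_Dp(u)\dd x\le C\Phi(\uu)$, it follows that
$$
|(f(u),z)|\le C\Phi^{1/2}\|(1+|u|)z\|+2\nu\|u\|\|z\|\le C\Phi\|z\|_1.
$$
The other terms of $\nabla\Phi$ grow at most linearly, so \eqref{Phi} is proved.

\medskip
{\it Step 2: Pathwise solutions.} The pair $\zz=[u,\dot u-\zeta]$ solves the unperturbed first-order system with the additional term $[\zeta,-\gamma\zeta]\in C(0,T;\h)$. The map $f:H^1_0\to L^2$ is Lipschitz on bounded sets, so a unique local solution exists. By \eqref{identity}, \eqref{drift} and \eqref{Phi},
$$
\frac{\mathrm d}{\mathrm dt}\Phi(\zz)\le C(1+\|\zeta\|_1)\Phi(\zz).
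$$
Hence the solution is global and is bounded on $[0,T]$ for bounded data. The Lipschitz property follows from the Gronwall lemma. For a controlled trajectory, \eqref{identity} and \eqref{drift} give $\frac{\mathrm d}{\mathrm dt}\Phi\le-\frac\alpha2\Phi+C+C|\ph|^2$. Together with \eqref{energy}, this implies \eqref{bounded}.

\medskip
{\it Step 3: Moments.} By the It\^o formula and \eqref{drift},
$$
\mathrm d\Phi\le(-\alpha\Phi+C)\dd t+\mathrm dM_t,\qquad\mathrm d\langle M\rangle_t=\es|G^*(\dot u+\alpha u)|^2\dd t\le C_3\es\Phi\dd t,
$$
where $M$ is a continuous local martingale. This gives \eqref{moment}. Now let $m(s)=\min(1,\frac12e^{\alpha s/2})$. Then $\frac12\le m\le1$, $\dot m\le\alpha m/2$, and $m(t)=1$ for $t\ge2/\alpha$. Put $\varkappa=\alpha/(2C_3)$ and $\tilde M_t=\eta\int_0^tm\dd M$. If $\eta\es\le\varkappa$, then $\frac12\langle\tilde M\rangle_t\le\frac{\eta\alpha}4\int_0^tm\Phi\dd s$. Differentiating $\eta m\Phi$, we obtain
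$$
\eta m(t)\Phi(\uu(t))+\frac{\eta\alpha}4\int_0^tm\Phi\dd s\le\frac\eta2\Phi(\vv)+C\eta t+\tilde M_t-\tfrac12\langle\tilde M\rangle_t.
$$
Since $\exp(\tilde M-\frac12\langle\tilde M\rangle)$ is a supermartingale, \eqref{expmoment} follows.

Finally, take $\eta=\varkappa/\es$ and $t=2/\alpha$. Then $P_te^{\eta\Phi}\le\frac12e^{\eta\Phi}+\frac12e^{C\eta}$, and hence $P_{nt}e^{\eta\Phi}\le2^{-n}e^{\eta\Phi}+e^{C\eta}$. For a stationary measure $\mu$ and any $L>0$, this gives
$$
\int\min(e^{\eta\Phi},L)\dd\mu\le\int\min(2^{-n}e^{\eta\Phi}+e^{C\eta},L)\dd\mu.
$$
Letting $n\to\infty$ and then $L\to\infty$, we get $\int e^{\eta\Phi}\dd\mu\le e^{C\eta}$. The Chebyshev inequality now yields \eqref{tail}.
\end{proof}

\subsection{Asymptotic compactness}
\begin{lemma}\label{l:compact}
If $\vv_n\in B_R$, $J(\ph_n)\le M$ and $t_n\to\infty$, then the sequence $S^{\ph_n}(t_n;\vv_n)$ is precompact in $\h$. There is a compact set $\cK=\cK(R,M)$ such that $\dist(S^\ph(t;\vv),\cK)\to0$ as $t\to\infty$, uniformly in $\vv\in B_R$ and $J(\ph)\le M$.
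\end{lemma}
\begin{proof}
We use Ball's energy method \cite{Ball}. Put $\uu_n(t)=S^{\ph_n}(t_n+t;\vv_n)$ and $\tilde\ph_n(t)=\ph_n(t_n+t)$. By \eqref{bounded} and the equation, the functions $\uu_n$ are uniformly bounded in $\h$ and equicontinuous in $L^2\times H^{-1}$. Passing to a subsequence, we may assume that $\uu_n(t)\rightharpoonup\uu(t)$ in $\h$ for every $t\le0$, and that $\tilde\ph_n\rightharpoonup\ph$ in $L^2(-T,0;\ell^2)$ for every $T$. Since the embedding $H^1\subset L^4$ is compact, $\uu$ is a bounded weak solution of the equation with control $\ph$. As $h-f(u)+G\ph$ belongs to $L^2(-T,0;L^2)$, this solution is continuous in $\h$ and satisfies \eqref{identity}.

Let $\Psi=\cE_{\gamma/2}$. The function $\Psi-\frac12|\cdot|^2$ is weakly sequentially continuous on $\h$. Identity \eqref{identity} with $a=\gamma/2$ can be written as
$$
\Psi(\uu_n(0))=e^{-\gamma T}\Psi(\uu_n(-T))+\int_{-T}^0e^{\gamma s}\Bigl[Q(\uu_n)+\bigl(\tilde\ph_n,G^*(\dot u_n+\tfrac\gamma2u_n)\bigr)_{\ell^2}\Bigr]\dd s,
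$$
where the function $Q(\uu)=\gamma(\Psi(\uu)-\frac12|\uu|^2)-\frac\gamma2(f(u)-h,u)$ is weakly sequentially continuous and bounded on bounded sets. Since $G^*$ is compact, $G^*(\dot u_n+\frac\gamma2u_n)$ converges strongly in $L^2(-T,0;\ell^2)$. So the integral converges to the corresponding integral for $\uu$. Comparing with the same identity for $\uu$, we get
$$
\limsup_{n\to\infty}\Psi(\uu_n(0))\le\Psi(\uu(0))+Ce^{-\gamma T}.
$$
Letting $T\to\infty$, we find that $\limsup|\uu_n(0)|\le|\uu(0)|$. Hence $\uu_n(0)\to\uu(0)$ strongly.

For the second assertion, let $\cK$ be the set of limits of all convergent sequences $S^{\ph_n}(t_n;\vv_n)$ as in the statement. By the first assertion and a diagonal argument, $\cK$ is compact and attracts these trajectories uniformly.
\end{proof}

\addcontentsline{toc}{section}{Bibliography}
\begin{thebibliography}{99}
\small
\bibitem{AS} A.~Agrachev and A.~Sarychev. Navier--Stokes equations: controllability by means of low modes forcing. {\it J. Math. Fluid Mech.} 7 (2005).
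\bibitem{Alb} J.~H. Albert. Genericity of simple eigenvalues for elliptic PDE's. {\it Proc. Amer. Math. Soc.} 48 (1975).
\bibitem{Ball} J.~M. Ball. Global attractors for damped semilinear wave equations. {\it Discrete Contin. Dyn. Syst.} 10 (2004).
\bibitem{BM} E.~Bierstone and P.~Milman. Semianalytic and subanalytic sets. {\it Publ. Math. IH\'ES} 67 (1988).
\bibitem{BC} Z.~Brze\'zniak and S.~Cerrai. Large deviations principle for the invariant measures of the 2D stochastic Navier--Stokes equations on a torus. {\it J. Funct. Anal.} 273 (2017).
\bibitem{BKS} O.~Butkovsky, A.~Kulik and M.~Scheutzow. Generalized couplings and ergodic rates for SPDEs and other Markov models. {\it Ann. Appl. Probab.} 30 (2020).
\bibitem{CR} S.~Cerrai and M.~R\"ockner. Large deviations for invariant measures of stochastic reaction-diffusion systems with multiplicative noise and non-Lipschitz reaction term. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} 41 (2005).
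\bibitem{CSX} Y.~Chen, A.~Shirikyan and S.~Xiang. Large deviations from a stable steady state for damped dispersive PDEs with vanishing random kicks. arXiv:2610.36815.
\bibitem{DPZ} G.~Da Prato and J.~Zabczyk. {\it Stochastic Equations in Infinite Dimensions}. Cambridge University Press, 1992.
\bibitem{DZ} A.~Dembo and O.~Zeitouni. {\it Large Deviations Techniques and Applications}. 2nd ed., Springer, 1998.
\bibitem{FK} J.~Feng and T.~G. Kurtz. {\it Large Deviations for Stochastic Processes}. American Mathematical Society, 2006.
\bibitem{FW} M.~I. Freidlin and A.~D. Wentzell. {\it Random Perturbations of Dynamical Systems}. 3rd ed., Springer, 2012.
\bibitem{HM06} M.~Hairer and J.~C. Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. {\it Ann. of Math.} 164 (2006).
\bibitem{HM08} M.~Hairer and J.~C. Mattingly. Spectral gaps in Wasserstein distances and the 2D stochastic Navier--Stokes equations. {\it Ann. Probab.} 36 (2008).
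\bibitem{HMS} M.~Hairer, J.~C. Mattingly and M.~Scheutzow. Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. {\it Probab. Theory Related Fields} 149 (2011).
\bibitem{KNS} S.~Kuksin, V.~Nersesyan and A.~Shirikyan. Mixing via controllability for randomly forced nonlinear dissipative PDEs. {\it J. \'Ec. polytech. Math.} 7 (2020).
\bibitem{LL} R.~Liu and K.~Lu. Spectral gap for the three-dimensional damped cubic wave equation with degenerate noise. arXiv:2608.28459.
\bibitem{LLSW} R.~Liu, K.~Lu, L.~Shi and B.~Wang. Exponential mixing and Freidlin--Wentzell large deviation principle for Markov cocycles. arXiv:2607.06242.
\bibitem{LTZ} Y.~Liu, B.~Tang and R.~Zhang. Large deviation principles for the stationary solutions and invariant measures of a class of SPDE with locally monotone coefficients. arXiv:2604.22461.
\bibitem{LXZ} Z.~Liu, S.~Xiang and Z.~Zhang. Exponential mixing for the stochastic Allen--Cahn equation with localized white noise. arXiv:2605.06009.
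\bibitem{Mar14} D.~Martirosyan. Exponential mixing for the white-forced damped nonlinear wave equation. {\it Evol. Equ. Control Theory} 3 (2014).
\bibitem{Mar17} D.~Martirosyan. Large deviations for stationary measures of stochastic nonlinear wave equations with smooth white noise. {\it Comm. Pure Appl. Math.} 70 (2017); arXiv:1502.04964.
\bibitem{Mar18} D.~Martirosyan. Large deviations for invariant measures of the white-forced 2D Navier--Stokes equation. {\it J. Evol. Equ.} 18 (2018).
\bibitem{Puh03} A.~A. Puhalskii. On large deviation convergence of invariant measures. {\it J. Theoret. Probab.} 16 (2003).
\bibitem{Puh23} A.~A. Puhalskii. Large deviation limits of invariant measures. {\it Stoch. Dyn.} 23 (2023).
\bibitem{RT} L.~Rey-Bellet and L.~E. Thomas. Asymptotic behavior of thermal nonequilibrium steady states for a driven chain of anharmonic oscillators. {\it Comm. Math. Phys.} 215 (2000).
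\bibitem{Shi} A.~Shirikyan. Control and mixing for 2D Navier--Stokes equations with space-time localised noise. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015).
\bibitem{Sow} R.~Sowers. Large deviations for the invariant measure of a reaction-diffusion equation with non-Gaussian perturbations. {\it Probab. Theory Related Fields} 92 (1992).
\end{thebibliography}
\end{document}
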